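\documentclass[prb]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The scaling law for the energy correlation in the long-range Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponent $\eta'$ of the critical energy correlation is expected to obey $\eta'=d+2-2/\nu$. We prove this law for the Ising chain with couplings $r^{-1-\sigma}$, for every $0<\sigma<1$. The proof uses no exact solution, small parameter or scaling hypothesis, and gives an estimate up to constant factors that does not presuppose the existence of exponents. We also obtain the crossover of the four-spin correlation above the critical temperature and express the specific heat through the critical correlation.
\end{abstract}

\maketitle

The critical behavior of a ferromagnet is believed to be fixed by two exponents. Davatolhagh\cite{D} observed that both can be read off at the critical point itself, from the correlations of the order parameter and of the energy density:
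\begin{equation}
G_{\rm m}(r)\sim r^{-(d-2+\eta)},\qquad G_{\rm E}(r)\sim r^{-(d-2+\eta')}.
\end{equation}
Suppose that the only relevant length is $\xi\sim t^{-\nu}$, where $t=(T-T_c)/T_c$. Summing $G_{\rm E}$ up to $\xi$ gives the specific heat exponent $\alpha=(2-\eta')\nu$. Josephson's relation $2-\alpha=d\nu$ then gives
\begin{equation}
\eta'=d+2-2/\nu. \label{law}
\end{equation}

This argument rests on the scaling hypothesis. Outside mean-field and hierarchical models, the proofs of Eq.~(\ref{law}) known to us are planar. They cover the solvable Ising model\cite{exact} and weakly coupled Ashkin--Teller and eight-vertex models.\cite{BFM} The strongest result is that of Duminil-Copin and Manolescu\cite{DM} for the random-cluster model with $1<q\le4$, which extends Kesten's work on percolation.\cite{Kesten} The relations recently proved in three dimensions by Li, Mei and Xia\cite{LMX} concern the magnetic exponents. For long-range models, nonclassical thermal exponents have been derived rigorously at weak coupling just below the upper critical dimension.\cite{Slade} Further away, Eq.~(\ref{law}) has been used and tested numerically.\cite{AM,Zheng}

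We prove the law for the chain of spins $S_x=\pm1$, $x\in\mathbb Z$, with Hamiltonian $-\sum_xH_x$, where
\[
H_x=\tfrac12\sum_{y\ne x}J_{xy}S_xS_y,\qquad J_{xy}=|x-y|^{-1-\sigma},\qquad 0<\sigma<1.
\]
For $\sigma>1/2$ the chain is below its upper critical dimension, and no exact solution is known. It has a finite critical inverse temperature $\beta_c$, at which the susceptibility $\chi$ diverges.\cite{Dyson} We use the free-boundary state with $\beta_c/2\le\beta\le\beta_c$, and a label $c$ refers to $\beta_c$. Semicolons denote cumulants. With $\epsilon_x=S_xS_{x+1}$, put
\[
G(r)=\av{S_0S_r},\quad w_4(r)=\av{\epsilon_0;\epsilon_r},\quad G_{\rm E}(r)=\av{H_0;H_r},\quad C_V=\beta^2\sum_rG_{\rm E}(r).
\]
Correlations never decay exponentially in this model. The correlation length is $\xi=\chi^{1/\sigma}$, which we check below is the distance at which $G$ leaves its critical power law. Unless stated otherwise, the constants $c,C>0$ depend only on $\sigma$, and $A\asymp B$ means $cB\le A\le CB$. The argument of $w_4$ is rounded down to an integer.

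\begin{theorem}
There are $\beta_0<\beta_c$ and $r_0$ such that, for $\beta_0\le\beta<\beta_c$ and $r\ge r_0$,
\begin{gather}
t\,\xi\,\sqrt{w_4^c(\xi)}\asymp1, \label{main}\\
w_4(r)\asymp w_4^c(\min\{r,\xi\})\,(1+r/\xi)^{-2-2\sigma}, \label{cross}\\
G_{\rm E}^c(r)\asymp w_4^c(r),\qquad C_V\asymp\sum_{0\le n\le\xi}w_4^c(n). \label{heat}
\end{gather}
Consequently, $G^c_{\rm E}(r)=r^{1-\eta'+o(1)}$ for some $\eta'$ if and only if $\xi=t^{-\nu+o(1)}$ for some $\nu$. In that case $\eta'=3-2/\nu$, and $C_V=t^{-\alpha+o(1)}$ with $\alpha=\max\{0,(2-\eta')\nu\}=\max\{0,2-\nu\}$.
\end{theorem}

The overall plan follows Kesten:\cite{Kesten} we show that a critical quantity is stable below $\xi$ and then integrate in the temperature. Planar crossing estimates are replaced by a factorization of four-spin correlations. It is modeled on the factorization of harmonic functions of stable processes.\cite{BKK}

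Set $a=(1+\sigma)/2$ and $b=(1-\sigma)/2$. We regard functions of the spins as formal power series. Such a series is \emph{positive} if its coefficients are nonnegative, and $F\preceq F'$ means that $F'-F$ is positive. The letters $Q$ and $X$ denote positive quadratic and linear forms. We use Griffiths' inequalities, Ginibre's inequality,\cite{Ginibre} and Newman's inequality\cite{Newman}
\begin{equation}
\av{S_uF}\le\sum_w\av{S_uS_w}\av{\partial_wF}\qquad(F\text{ positive},\ \partial_w=\partial/\partial S_w). \label{newman}
\end{equation}
The last contains Lebowitz' inequality. It also gives $\av{e^X}\le e^{\av{X^2}/2}$ and $\av{S_ue^X}\le\av{S_uX}\av{e^X}$.

By reflection positivity and the infrared bound,\cite{IR} $G(x)$ decreases with $|x|$ and $G(x)\le C(1+|x|)^{-2b}$. We recall the matching lower bound. With $\chi_n=\sum_{|u|\le n}G(u)$, the Simon--Lieb inequality\cite{SL} gives
\[
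\chi\le\chi_n+\beta\chi\sum_{|u|\le n<|v|}G(u)J_{uv}\le\chi_n+C\chi\,\chi_nn^{-\sigma}.
\]
Hence $\chi_n\ge cn^\sigma$ for $n\le\xi$. Also $\chi_n\le Cx^\sigma+2nG(x)$ for $1\le x\le n$. Taking $n$ to be a large multiple of $x$ yields
\begin{equation}
G(x)\asymp(1+|x|)^{-2b}\qquad(|x|\le c\xi). \label{two}
\end{equation}
For $|x|\gg\xi$ the bound $G(x)\le\chi/|x|$ is much smaller than this power. Thus $\xi$ is the crossover length, and $\eta=2-\sigma$.

For real $r\ge1$ let $B(x,r)=\{u:|u-x|\le r\}$. We measure the strength of $Q$ at scale $r$ by its covariance with a squared block spin:
\[
g_{x,r}(u)=\frac{r^a}{(r+|u-x|)^{2a}},\qquad \Phi_{x,r}=\sum_ug_{x,r}(u)S_u,\qquad \kappa_{x,r}(Q)=\av{Q;\Phi_{x,r}^2}.
\]
We omit the center when $x=0$ and write $B_r=B(0,r)$. Summing the upper bound on $G$ gives
\begin{equation}
\av{S_u\Phi_{x,r}}\le\frac{Cr^b}{(r+|u-x|)^{2b}},\qquad
\av{\Phi_{x,r}\Phi_{y,s}}\le\frac{C(rs)^b}{(r+s+|x-y|)^{2b}}. \label{kernel}
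\end{equation}
Covariances of positive series are nonnegative, so $r^{2a}\kappa_{x,r}(Q)$ increases with $r$. For the same reason,
\begin{equation}
\kappa_{x,r}(Q)\asymp\kappa_{y,s}(Q)\qquad\text{if } s\asymp r \text{ and } |x-y|\le Cr. \label{harnack}
\end{equation}
We use Eq.~(\ref{harnack}) freely.

\begin{theorem}
There is $L=L(\sigma)$ such that, if $Q$ is supported in $B_r$ and $Q'$ outside $B_{5Lr}$, then
\[
\av{Q;Q'}\asymp\kappa_r(Q)\,\kappa_r(Q').
\]\end{theorem}

Until Theorem 2 is proved we work in a large finite chain. No constant depends on its length, so the bounds on cumulants in terms of $\kappa$ pass to the limit. We begin with three inequalities. The lowest nontrivial order of the first expresses the monotonicity of the fourth Ursell function.\cite{CJN}

\begin{lemma}
The following hold in any finite Ising ferromagnet in zero field.

(a) $\av{Qe^X}/\av{e^X}\le\av{Q}+\frac12\av{Q;X^2}$.

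(b) Let $Z(k)=\av{e^{\sum k_uS_u}}$ and $kGk'=\sum k_u\av{S_uS_v}k'_v$. As series in $k$ and $k'$,
\[
Z(k)Z(k')\preceq Z(k+k')\preceq Z(k)Z(k')\,e^{kGk'}.
\]

(c) Let $\av{\cdot}'$ have the extra Boltzmann factor $e^V$, with $V$ a positive quadratic form. Then $\av{Q;Q'}'\ge e^{-2\av V'}\av{Q;Q'}$. If $V=XX'$, and $(Q,X)$ and $(Q',X')$ live on two noninteracting sets of spins, then
\[
\av{Q;Q'}'\ge\tfrac12e^{-2\av V'}\av{Q;X^2}\av{Q';X'^2}.
\]
\end{lemma}

\begin{proof}
We use random currents.\cite{Aiz} Write $S_A=\prod_{x\in A}S_x$. Let $\mu_{A,A'}$ be the measure on pairs of currents with sources $A$ and $A'$, of total mass $\av{S_A}\av{S_{A'}}$. Clusters refer to the sum of the two currents. By the switching lemma, on functions of this sum $\mu_{A,A'}$ equals $\mu_{A\triangle A',\emptyset}$ restricted to the event that every cluster contains an even number of points of $A'$.

(a) Take $Q=S_xS_y$, and represent the field $X=\sum h_uS_u$ by bonds to a ghost site. By switching, $\av{S_xS_y;S_u}_h$ is the weight of the event that $x$ and $y$ lie in different clusters, one containing $u$ and the other the ghost. Conditioning on the cluster $K$ of $u$ gives
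\[
\av{S_xS_y;S_u}_h=\sum_{K\ni u,y;\ K\not\ni x}W_{uy}(K)\left(\frac{\mathcal Z_{K^c}(h)}{\mathcal Z(h)}\right)^{2}\av{S_x}_{K^c,h}+(x\leftrightarrow y).
\]
Here $\mathcal Z$ and $\mathcal Z_{K^c}$ are the partition functions with and without $K$. The internal weight $W_{uy}(K)$ does not depend on $h$, because $K$ is not joined to the ghost. By Griffiths' inequality the ratio is largest at $h=0$. By Eq.~(\ref{newman}), $\av{S_x}_{K^c,h}\le\sum_vh_v\av{S_xS_v}_{K^c}$. After these two replacements the sum is the same cluster decomposition of $\sum_vh_v\av{S_xS_y;S_uS_v}$. Integrating along the ray from $0$ to $h$ proves (a).

(b) The left inequality is Griffiths'. The right one states that
\[
\av{S_AS_{A'}}\le\sum_M\av{S_{A\setminus M}}\av{S_{A'\setminus M}}\prod_{(x,y)\in M}\av{S_xS_y},
\]
where $M$ runs over partial matchings between $A$ and $A'$. We may assume that all sites are distinct, by attaching copies with infinitely strong bonds. Under $\mu_{A\cup A',\emptyset}$, choose one point of $A$ in each cluster that contains an odd number of them, and call the chosen set $A_0$. Switch the sources $A\setminus A_0$ to the second current. This bounds $\av{S_AS_{A'}}$ by $\sum_{A_0}\av{S_{A\setminus A_0}}P(A_0,A')$, where $P$ is the normalized weight of single currents with sources $A_0\cup A'$ that connect no two points of $A_0$.

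In such a current, follow the backbone\cite{Aiz} from $x\in A_0$ until it meets another source $y$. Necessarily $y\in A'$. The backbones from $x$ to $y$ have total weight at most $\av{S_xS_y}$. What remains is a current of the same kind on a graph with some bonds deleted. Induction and Griffiths' inequality therefore give
\[
P(A_0,A')\le\sum_\pi\av{S_{A'\setminus\pi(A_0)}}\prod_{x\in A_0}\av{S_xS_{\pi(x)}},
\]
summed over injections $\pi:A_0\to A'$.

(c) With a tilde for an independent copy,
\[
2\av{e^V}^2\av{Q;Q'}'=\av{(Q-\tilde Q)(Q'-\tilde Q')e^{V+\tilde V}}.
\]
Every order of the exponential is nonnegative by Ginibre's inequality, and $\av{e^V}\le e^{\av V'}$ by Jensen's. Keep order zero for the first claim and order two for the second.
\end{proof}

A \emph{subsystem} has couplings $0\le I_{uv}\le\beta J_{uv}$ and expectation $\av\cdot_I$. We write $\av\cdot_D$ when the spins outside $D$ are deleted. Given a subsystem and forms $Q_1,\dots,Q_n$ supported in disjoint sets $D_i$, with $n\ge0$, put
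\[
m_i=\av{Q_i}_{D_i},\qquad \Omega(F)=\Big\langle F\prod_i(Q_i-m_i)\Big\rangle_I .
\]
Expanding the Boltzmann factors of the bonds that leave the $D_i$ shows that $\Omega(F)\ge0$ for positive $F$. Cumulants are unchanged by the shifts $m_i$, so bounds on $\Omega$ for all subfamilies of the $Q_i$ give bounds on cumulants.

If $n=1$ and the couplings inside $D$ are the full ones, Griffiths' inequality and Lemma 1(a) give
\begin{equation}
\Omega(e^X)\le e^{\av{X^2}/2}\Big[\av Q-\av Q_D+\tfrac12\av{Q;X^2}\Big]. \label{one}
\end{equation}
The expectations on the right refer to the full chain.

\begin{lemma}
Let $1\le\tau\le r$ and $\zeta=(r/\tau)^a\tau^{-b}$. Let $u,v\in B_{20r}$ be at distance greater than $\tau$ from every $D_i$. Put $m_{uv}=\av{S_uS_v}_{B(u,\tau)}$ if $v\in B(u,\tau)$, and $m_{uv}=0$ otherwise. Then
\[
\Omega(S_u\Phi_r^j)\le C\zeta\,\Omega(e^{\Phi_r})\quad(j\le3),\qquad
0\le\Omega\big((S_uS_v-m_{uv})\Phi_r^j\big)\le C\zeta^2\,\Omega(e^{\Phi_r})\quad(j\le2).
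\]
\end{lemma}

\begin{proof}
Let $E=B(u,s)$ with $\tau/2\le s\le\tau$. Expand the bonds leaving $E$, apply Eq.~(\ref{newman}) inside $E$, and resum. For positive $F$ this gives
\[
\Omega(S_uF)\le\sum_{w\in E}\av{S_uS_w}_E\,\Omega\Big(\partial_wF+F\sum_{y\notin E}I_{wy}S_y\Big).
\]
Now average over $s$. A bond $wy$ leaves $E$ with probability at most $2|w-y|/\tau$. For $\tau/2<|y-u|\le2\tau$, the mean coefficient of $FS_y$ is therefore at most
\[
C\tau^{-1}\sum_{w\in B(u,\tau),\,w\ne y}G(w-u)|w-y|^{-\sigma}\le C\tau^{-1}.
\]
For larger $|y-u|$ it is at most $C\tau^\sigma|y-u|^{-2a}$. Both bounds are at most $C\tau^{-b}g_{u,\tau}(y)\le C\zeta g_r(y)$. Hence
\[
\Omega(S_uF)\le C\zeta\,\Omega(\Phi_rF)+\sum_{w\in B(u,\tau)}\av{S_uS_w}_{B(u,\tau)}\,\Omega(\partial_wF).
\]
Take first $F=\Phi_r^j$ and then $F=S_v\Phi_r^j$. Use $\av{S_u\Phi_r}\le C\zeta$ and $\Phi_r^j\preceq j!\,e^{\Phi_r}$. The lower bound is the positivity of $\Omega$, with $B(u,\tau)$ as an additional set.
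\end{proof}

Call $(x,r)$ an \emph{inner screen} for $Q$ if $Q$ is supported in $B(x,r)$, and an \emph{outer screen} if $Q$ is supported outside $B(x,5r)$. For $r\le\rho\le5r$, cut the chain into $B(x,\rho)$ and its complement, and let $D(\rho)$ be the side containing $Q$. Given $0<\ell\le r$, let $W$ and $V$ be the sums of $\beta J_{uv}S_uS_v$ over the crossing bonds of length at most $\ell$ and greater than $\ell$, respectively.

There are at most $C\min\{n,r\}$ crossing bonds of length $n$, and $J_{uv}G(u-v)\le C|u-v|^{-2}$. Thus, for some $p=p(\sigma)$,
\begin{equation}
|W|\le C\ell^{2b},\qquad e^{2\av V}\le C(r/\ell)^p,\qquad V\preceq C(r/\ell)^{2a}\Phi_{x,r}^2, \label{cut}
\end{equation}
where $|W|$ is the sum of the coefficients. The first bound uses $\sigma<1$.

\begin{lemma}
If $(x,r)$ is a screen for $Q$ and $2r\le\rho\le4r$, then
\[
\delta(\rho):=\av Q-\av Q_{D(\rho)}\le C\kappa_{x,r}(Q).
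\]
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_{x,r}(Q)$. Take $\rho,\rho'\in[r,5r]$ with $D(\rho')\subset D(\rho)$, where $\tau=|\rho-\rho'|\le r$ is a positive integer. Let $\ell\le\tau/4$. Starting from the cut chain, switch on $W$ and then $V$.

During the first stage $\av Q_I$ grows at the rate $\av{Q;W}_I$. We bound this rate by Lemma 2, with the set $D(\rho')$ and radius $\tau/2$, and by Eq.~(\ref{one}). During the second stage Lemma 1(c) gives $\av{Q;V}_I\le e^{2\av V}\av{Q;V}$. With Eq.~(\ref{cut}) we obtain
\[
\delta(\rho)\le C(r/\ell)^{p+2a}\kappa+C(r/\tau)^{2a}(\ell/\tau)^{2b}\,[\delta(\rho')+\kappa].
\]
For $\ell<1$ we have $W=0$, and the last term is absent. In particular $\delta(\rho)\le Cr^{p+2a}\kappa$ throughout $[r,5r]$.

Put $q=(p+2a)(1+a/b)$ and $\ell=c\tau(\tau/r)^{a/b}$. For small $c$,
\[
\delta(\rho)\le C(r/\tau)^q\kappa+2^{-q-1}\delta(\rho').
\]
Start from $\rho\in[2r,4r]$ and iterate with $\tau=\lfloor2^{-k}r\rfloor$ for $1\le k\le\log_2r$. The cut moves by at most $r$ in total. The terms form a geometric series, and the remainder is at most $Cr^{-q-1}r^{p+2a}\kappa$.
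\end{proof}

Two inner screens $(x,r)$ and $(x',r')$ are \emph{separated} if $|x-x'|\ge L(r+r')$. An inner screen $(x,r)$ and an outer screen $(x',r')$ are separated if $|x-x'|\le r'$ and $Lr\le r'$. From now on $D_i$ is the side $D(2r_i)$ for an inner screen and $D(4r_i)$ for an outer one.

\begin{lemma}
There is $L\ge10$ with the following property. Let $Q_1,\dots,Q_n$, $1\le n\le3$, have pairwise separated screens $(x_i,r_i)$, and let $X\preceq M\Phi_{x_i,r_i}$ for every $i$. In any subsystem with full couplings inside each $D_i$,
\[
\Omega(e^X)\le C_M\prod_i\kappa_{x_i,r_i}(Q_i).
\]
\end{lemma}

\begin{proof}
Let $U_i$ be the side $D(3r_i)$ of the $i$th screen. For $u\in U_i$ let $d_u$ be its distance to the other side, and put
\[
f_i(u)=g_{x_i,r_i}(u)\,(1+r_i/d_u)^\sigma,\qquad\Psi_i=\sum_{u\in U_i}f_i(u)S_u .
\]

Consider first a single form and drop the index. We have $\Psi\preceq C\Phi_{x,r}+\Psi'$, where $\Psi'$ is the part with $d_u\le r/2$. The coefficients of $\Psi'$ are at most $Cr^{-b}d_u^{-\sigma}$, and their sum is at most $Cr^b$. A dyadic range $d_u\asymp s$ contributes at most $C(s/r)^b$ to $\av{\Psi'^2}^{1/2}$, so $\av{\Psi^2}\le C$. Lemma 2 with $\tau=r/2$, together with Eq.~(\ref{one}) and Lemma 3, gives $\av{Q;\Psi^2}\le C\kappa_{x,r}(Q)$. Applying Eq.~(\ref{one}) again and using spin-flip symmetry, we get, for all real $y$,
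\begin{equation}
0\le\av{(Q-m)e^{y\Psi}}_I\le Ce^{Cy^2}\kappa_{x,r}(Q). \label{branch}
\end{equation}

Next sum over the spins in the set $R$ outside all the $U_i$. Let $Z$ be the generating function of the subsystem on $R$. Put $k_i(w)=\sum_{u\in U_i}I_{uw}S_u$ for $w\in R$, and let $k_0$ be the coefficients of $X$ on $R$. Let $X_0$ be the rest of $X$, and $V_0$ the direct interaction between different $U_i$. If $\av\cdot_0$ is the product state on the $U_i$, then
\[
\Omega(e^X)=\frac{\av{e^{V_0+X_0}Z(k_0+\dots+k_n)\prod_i(Q_i-m_i)}_0}{\av{e^{V_0}Z(k_1+\dots+k_n)}_0}.
\]
By Lemma 1(b), the denominator is at least $\prod_{i\ge1}\av{Z(k_i)}_0$. In the numerator, positivity allows us to replace $Z(k_0+\dots+k_n)$ by $\prod_iZ(k_i)\exp\sum_{i<j}k_iGk_j$. Each weight $Z(k_i)$ with $i\ge1$ turns $U_i$ into an independent copy of the subsystem on $U_i\cup R$. Also $Z(k_0)\le C_M$.

It remains to bound the exponent. Put $h_u=\beta\sum_{w\notin U_i}J_{uw}S_w$ for $u\in U_i$. Then $h_u\preceq Cd_u^{-a}\Phi_{u,d_u}$. For an outer screen and $d_u\ge r_i$ we use instead $h_u\preceq Cg_{x_i,r_i}(u)\Phi_{x_i,r_i}$. Equation~(\ref{kernel}) then gives
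\[
\av{h_uX}\le CMf_i(u),\qquad \beta J_{uv}+\av{h_uh_v}\le CL^{-b}f_i(u)f_j(v)\quad(u\in U_i,\ v\in U_j,\ i\ne j).
\]
Indeed, the ratio of the left side to $f_i(u)f_j(v)$ is at most $C(r_ir_j/|x_i-x_j|^2)^b$ for two inner screens, and at most $C(r_i/r_j)^b$ if screen $j$ is outer. These constants do not depend on $L$.

The exponent is therefore $\preceq CM\sum_i\Psi_i+CL^{-b}(\sum_i\Psi_i)^2$. Linearize the square with a standard Gaussian variable $z$. The copies become independent, and Eq.~(\ref{branch}) applies to each. What is left is the Gaussian average of $\exp[C(M+L^{-b/2}|z|)^2]$, which is finite for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
The screens $(0,r)$ for $Q$ and $(0,Lr)$ for $Q'$ are separated. Lemma 4 gives the upper bound, since $\av{Q;Q'}\le\Omega(1)$.

For the lower bound cut at $\rho=5r$ and take $\ell\le r/4$. Write $\kappa=\kappa_r(Q)$ and $\kappa'=\kappa_r(Q')$. Consider any subsystem that differs from the full chain only on crossing bonds, and any positive $W'\preceq W$. Lemmas 2 and 4, with $\tau=r$, give
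\begin{equation}
|\av{Q;\Phi_r^2;W'}_I|\le C(\ell/r)^{2b}\kappa,\qquad |\av{Q;Q';W'}_I|\le C(\ell/r)^{2b}\kappa\kappa'. \label{short}
\end{equation}
The analogue of the first bound holds for $Q'$.

We first show that $\av{Q;\Phi_r^2}_D\ge c\kappa$, where $D$ is the side containing $Q$. Fix $\ell/r$ so small that the subsystem $I$ with $W$ removed has $\av{Q;\Phi_r^2}_I\ge\kappa/2$. With $m=\av Q_D$, positivity gives
\[
\kappa/2\le2\av{(Q-m)e^{\Phi_r}}_I .
\]
Condition on the spins outside $D$. They produce fields $h_u\preceq Cg_r(u)\Phi_r$ on $D$. By Ginibre's inequality, replacing all fields by their absolute values increases the mean of $Q$. Lemma 1(a) then bounds the conditional mean of $Q-m$ by
\[
\tfrac12\sum_{u,v\in D}\av{Q;S_uS_v}_D\,(|h_u|+g_r(u))(|h_v|+g_r(v)).
\]
Since $\av{h_u^4}_I\le Cg_r(u)^4$ and $\av{e^{2\Phi_r}}_I\le C$, H\"older's inequality proves the claim. The same argument applies to $Q'$.

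Now start from the cut chain and give each crossing bond the coupling $\frac12\beta g_r(u)g_r(v)$, which is at most $\frac12\beta J_{uv}$. By Lemma 1(c), the covariance of $Q$ and $Q'$ is then at least $c\kappa\kappa'$. Choose a new, sufficiently small constant $\ell/r$. By Eq.~(\ref{short}), raising the crossing bonds of length at most $\ell$ to full strength reduces this lower bound by at most one half. By Lemma 1(c) and Eq.~(\ref{cut}), raising the remaining bonds costs only a constant factor.
\end{proof}

We return to the infinite chain and prove Theorem 1. Put
\[
r_0=30L,\qquad \Delta(r)=\kappa_r(\epsilon_0),\qquad N(r)=r\Delta(r).
\]
For $x\ne0$ we have $G(x)\le\tanh(\beta_c\sum_vJ_{0v})<1$, so $\Delta(r)\asymp1$ for bounded $r$. Theorem 2 and Eq.~(\ref{harnack}) give
\begin{equation}
w_4(r)\asymp\Delta(s)\kappa_s(\epsilon_r)\asymp\Delta(r)^2\qquad(r\ge r_0,\ 1\le s\le20r). \label{square}
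\end{equation}
If $Q$ is supported in $B_s$, then for $r\ge s$ and integers $R\ge r_0r$,
\begin{equation}
\frac{\kappa_s(Q)}{\Delta(s)}\asymp\frac{\av{Q;\epsilon_R}}{w_4(R)}\asymp\frac{\kappa_r(Q)}{\Delta(r)}. \label{transport}
\end{equation}
Thus every local quadratic form has the same dependence on the scale. Let $H_0^r$ be the part of $H_0$ with bonds of length at most $r$. Since $\frac12\epsilon_0\preceq H_0^r\preceq C\Phi_1^2$, Eqs.~(\ref{square}) and (\ref{transport}) imply
\begin{equation}
\kappa_r(H_0^r)\asymp\Delta(r). \label{sumrule}
\end{equation}

Let $\beta<\beta_c$ from now on. For a pair of spins at distance $\ell=|u-v|$,
\begin{equation}
\kappa_{u,\ell}(S_uS_v)\ge c\,\ell^{-2b}\qquad(1\le\ell\le\xi). \label{pair}
\end{equation}
To see this, take $y$ and $z$ within $\vartheta\ell$ of $u$ and $v$, with $\vartheta$ a small constant. For $\ell\ge1/\vartheta$, Griffiths' inequality and Eq.~(\ref{two}) give
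\[
\av{S_uS_v;S_yS_z}\ge G(u-y)G(v-z)-G(\ell)G(y-z)\ge c\,\ell^{-4b}.
\]
Summing over $y$ and $z$ proves Eq.~(\ref{pair}). For smaller $\ell$ use $y=u$ and $z=v$.

Apply Eq.~(\ref{transport}) to $Q=S_0S_{\lfloor s\rfloor}$. Lebowitz' inequality gives $\kappa_r(Q)\le C\min\{r^{-2b},\chi^2r^{-2a}\}$. Combining this with Eq.~(\ref{pair}) and the monotonicity of $r^{2a}\Delta(r)$, we find
\begin{equation}
\frac{\Delta(r)}{\Delta(s)}\le C\Big(\frac sr\Big)^{2b}\quad(s\le\min\{r,\xi\}),\qquad
\frac{\Delta(r)}{\Delta(\xi)}\asymp\Big(\frac\xi r\Big)^{2a}\quad(r\ge\xi). \label{decay}
\end{equation}

Next we show that $N$ grows at least as a power, which means that the energy is a relevant perturbation. For $1\le s\le\xi$,
\[
\sum_{0\le u\le s}\ \sum_{2s\le v\le\xi}v^{-2a}S_uS_v\preceq C\Phi_s^2 .
\]
Take the covariance with a distant $\epsilon_R$. Equations~(\ref{square}), (\ref{transport}) and (\ref{pair}) give $\sum_{2s\le v\le\xi}1/(vN(v))\le C/N(s)$. Hence $Y(s)=\int_s^{2\xi}dv/(vN(v))$ satisfies $Y(s)\asymp1/N(s)=-sY'(s)$. Integrating, we obtain a constant $0<\theta<2b$ with
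\begin{equation}
N(r)\ge c(r/s)^\theta N(s)\qquad(1\le s\le r\le\xi). \label{growth}
\end{equation}

We may differentiate correlations in $\beta$ term by term. Indeed, Lemma 1(b) bounds $\av{S_A;S_uS_v}$ by $\sum_{x,y\in A}G(u-x)G(v-y)$, which is summable against $J_{uv}$. In particular $\partial_\beta\chi=\sum_{y,z}\av{H_0;S_yS_z}$, and by monotone convergence this equals $\lim_{r\to\infty}r^{2a}\kappa_r(H_0^r)$. Equations~(\ref{sumrule}) and (\ref{decay}) therefore give
\begin{equation}
\partial_\beta\ln\chi\asymp N(\xi). \label{flow}
\end{equation}

The function $N$ in Eq.~(\ref{flow}) still depends on $\beta$. To replace it by its critical value, we estimate
\[
\partial_\beta w_4(r)=\sum_{\{u,v\}}J_{uv}\av{\epsilon_0;\epsilon_r;S_uS_v}\qquad(r_0\le r\le\xi).
\]
By the symmetry $x\mapsto r+1-x$, it suffices to treat the bonds whose distance to $\{0,r+1\}$ is $n=|u|$. Then $|v|\ge n$ and $|u-r|\ge n-1$. Call the bond \emph{short} if $|u-v|\le n/r_0$, and \emph{long} otherwise. We apply Lemma 4 in four cases.

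(i) For a short bond with $n\le r/10$, use the inner screens $(0,n/r_0)$ and $(u,n/r_0)$, and the outer screen $(0,n)$ for $\epsilon_r$. By Eq.~(\ref{square}), the cumulant is at most $Cw_4(r)\kappa_{u,n}(S_uS_v)$ in absolute value. By Eq.~(\ref{sumrule}), the sum over $v$ is at most $Cw_4(r)\Delta(n)$.

(ii) For a short bond with $r/10<n\le10r$, the inner screens $(0,r/r_0)$, $(r,r/r_0)$ and $(u,n/r_0)$ give the same bound.

(iii) For $n>10r$, use the inner screens $(0,r/r_0)$ and $(r,r/r_0)$, and the outer screen $(0,r)$ for the bond. The bound is $Cw_4(r)\kappa_r(S_uS_v)$. For a short bond, Theorem 2 at the scales $r/L$ and $n/(6L)$ gives
\[
\Delta(r)\kappa_r(S_uS_v)\asymp\av{\epsilon_0;S_uS_v}\asymp\Delta(n)\kappa_{u,n}(S_uS_v).
\]
The sum over $v$ is then at most $Cw_4(r)\Delta(n)^2/\Delta(r)$. For a long bond, Lebowitz' inequality and Eq.~(\ref{kernel}) give $\kappa_r(S_uS_v)\le Cr^{2b}n^{-4b}$. The long bonds contribute in total at most $Cw_4(r)r^{2b}\sum_{n>r}n^{-4b-\sigma}\le Cw_4(r)$.

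(iv) Group the long bonds with $n\le10r$ by the power of two $s$ with $s\le n+1<2s$. The interaction of each group is $\preceq C\Phi_s^2$. With $s'=\min\{s,r/r_0\}$, use the inner screen $(0,s')$ for $\epsilon_0$, the outer screen $(0,Ls')$ for $\epsilon_r$, and $X=\Phi_s$. Each of the at most $C\ln r$ groups contributes at most $Cw_4(r)$.

Adding the four cases gives
\[
|\partial_\beta\ln w_4(r)|\le C\Big[\ln r+\sum_{1\le n\le r}\frac{N(n)}n+\sum_{n>r}\frac{N(n)}n\,\frac{\Delta(n)}{\Delta(r)}\Big].
\]
By Eq.~(\ref{growth}), the first two terms are at most $CN(r)\le C(r/\xi)^\theta N(\xi)$. In the last sum, Eqs.~(\ref{decay}) and (\ref{growth}) bound the terms with $n\le\xi$ by $CN(\xi)n^{-1}(n/\xi)^\theta(r/n)^{2b}$. The terms with $n>\xi$ add at most $CN(\xi)(r/\xi)^{2b}$. Since $\theta<2b$, Eq.~(\ref{flow}) now gives
\[
|\partial_\beta\ln w_4(r)|\le C(r/\xi)^\theta\,\partial_\beta\ln\xi .
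\]
The free state is continuous from the left in $\beta$, so integration up to $\beta_c$ yields
\begin{equation}
\big|\ln w_4(r)-\ln w_4^c(r)\big|\le C(r/\xi)^\theta\qquad(r_0\le r\le\xi). \label{stable}
\end{equation}

Choose $\beta_0$ so that $\xi(\beta_0)\ge r_0$. Equation~(\ref{cross}) follows from Eqs.~(\ref{square}), (\ref{decay}) and (\ref{stable}). Moreover $N(\xi)\asymp N^c(\xi)$, and $N^c$ obeys Eq.~(\ref{growth}) at all scales. Integrating Eq.~(\ref{flow}) gives
\[
t\asymp\beta_c-\beta\asymp\int_\xi^\infty\frac{ds}{sN^c(s)}\asymp\frac1{N^c(\xi)},
\]
which is Eq.~(\ref{main}).

It remains to pass from $w_4$ to $G_{\rm E}$. Clearly $G_{\rm E}\ge w_4/4$. For $r\ge r_0$, split $H_0$ and $H_r$ at bond length $r/r_0$. The long part of $H_0$ is $\preceq Cr^{-a}S_0\Phi_r$, and similarly for $H_r$. The two short parts have covariance at most $C\Delta(r)^2$, by Theorem 2 and Eq.~(\ref{sumrule}). A short part and a long part have covariance at most $C\Delta(r)/r$, by Lemmas 2 and 4. The two long parts have covariance at most $C/r^2$, by Lebowitz' inequality. Thus
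\[
c\Delta(r)^2\le G_{\rm E}(r)\le C\,[\Delta(r)+1/r]^2 .
\]
At $\beta_c$ we have $1/r\le C\Delta^c(r)$, by Eq.~(\ref{growth}). Below $\beta_c$ we sum over $r$ and use Eq.~(\ref{cross}). This proves Eq.~(\ref{heat}).

Finally, $\xi$ takes all large values as $t\downarrow0$, and $cr^\theta\le N^c(r)\le Cr^\sigma$. The statements about exponents therefore follow by taking logarithms in Eqs.~(\ref{main}) and (\ref{heat}). Theorem 1 is proved.

We now compare with what is known about the chain. Let $\mathcal B=\sum_xG(x)^2$. The Aizenman--Graham inequality\cite{AG} gives $\partial_\beta\chi\ge c\chi^2/\mathcal B$ once $\mathcal B/\chi$ is small. Here $\mathcal B\le C\sum_{1\le n\le\xi}n^{-4b}$, so this condition holds near $\beta_c$. With Eqs.~(\ref{decay}), (\ref{flow}) and (\ref{stable}) we obtain
\[
c\,r^{-2(1-\sigma)}\Big(\sum_{1\le n\le r}n^{-2(1-\sigma)}\Big)^{-2}\le G^c_{\rm E}(r)\le C\,r^{-2(1-\sigma)}.
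\]
For $\sigma\le1/2$ both exponents therefore exist, with $\eta'=3-2\sigma$ and $\nu=1/\sigma$. This agrees with the known mean-field behavior.\cite{AG} For $\sigma<1/2$ the specific heat is bounded and $\alpha=(2-\eta')\nu$ fails, yet Eq.~(\ref{law}) holds.

For $\sigma>1/2$ the exponents are predicted to be nonclassical and to vary with $\sigma$. At $\sigma=0.616$, for example, Zheng\cite{Zheng} estimates the energy scaling dimension $(\eta'-1)/2$ as $0.4828$, whereas the Gaussian value is $0.384$. Antunes and Matos\cite{AM} measure this dimension from the thermal response, from a local energy, and from the full Hamiltonian density. Theorem 1 identifies the exponents $1-1/\nu$ and $(\eta'-1)/2$ behind these measurements, for either choice of energy. Table~\ref{tab} collects the values.

In summary, the law $\eta'=d+2-2/\nu$ holds for the long-range Ising chain for every $0<\sigma<1$, in the form of Eq.~(\ref{main}). The critical four-spin correlation alone determines the correlation length, the susceptibility and the specific heat above $T_c$, up to constant factors. For $\sigma>1/2$ we have not proved that the exponents exist or that they differ from their classical values. Equations~(\ref{main})--(\ref{heat}) need neither fact.

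\begin{table}[h]
\caption{Exponents of the long-range Ising chain. In the second row, the entries for $\eta'$, $\nu$ and $\alpha$ apply whenever $\eta'$ or $\nu$ exists. The third row converts the nonrigorous estimate of Ref.~\onlinecite{Zheng} by means of Theorem 1.\label{tab}}
\begin{ruledtabular}
\begin{tabular}{lcccc}
Range & $\eta$ & $\eta'$ & $\nu$ & $\alpha$\\
\colrule
$0<\sigma\le1/2$ & $2-\sigma$ & $3-2\sigma$ & $1/\sigma$ & $0$\\
$1/2<\sigma<1$ & $2-\sigma$ & $3-2/\nu$ & $1/\sigma\le\nu\le1/(1-\sigma)$ & $\max\{0,2-\nu\}$\\
$\sigma=0.616$ & $1.384$ & $1.966$ & $1.93$ & $0.07$\\
\end{tabular}
\end{ruledtabular}
\end{table}

\end{document}
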